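\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\T{{\mathbb T}}\def\A{{\mathbb A}}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lm}[thr]{Lemma}
\newtheorem{pr}[thr]{Proposition}
\newtheorem{co}[thr]{Corollary}
\begin{document}
\title[Lagrangian Tori in a Fixed Lagrangian Isotopy Class]
{Lagrangian Tori in a Fixed Lagrangian Isotopy Class:\\ Knotting Detected by Curves of Genus One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We construct infinitely many incompressible Lagrangian tori in products of surfaces, and in products of a circle with a fibered $3$-manifold, that are Lagrangian isotopic with zero flux and become Hamiltonian isotopic in finite covers, but are pairwise not Hamiltonian isotopic. We also find infinitely many inequivalent monotone Lagrangian tori in the four-torus. The invariant is a linking number with closed pseudoholomorphic curves of genus one.

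\section{Introduction and statement of the results}

Two Lagrangian surfaces in a symplectic $4$-manifold can be compared in three ways, each finer than the one before:
\smallskip

\noindent(E1) they are smoothly isotopic;

\noindent(E2) they are isotopic through Lagrangian surfaces;

\noindent(E3) they are Hamiltonian isotopic.
\smallskip

\noindent Classification under these relations is the Lagrangian knot problem of Eliashberg and Polterovich \cite{EP}.

Vidussi \cite{V} showed that homotopy does not imply (E1). His tori have the form $S^1\times\gamma$, where $\gamma$ is a curve in the fiber of a fibered $3$-manifold $N$. They are transferred from $S^1\times N$ to the knot surgery manifold $E(2)_K$. Fintushel and Stern \cite{FS} extended this to all nontrivial fibered knots. Seidel \cite{Se} showed, by twisting along Lagrangian spheres, that (E1) does not imply (E2).

Between (E2) and (E3) there is an elementary obstruction, the flux. The subtler obstructions in use come from holomorphic discs and Floer theory. They distinguish the tori of Chekanov \cite{Ch} and Vianna \cite{Vi} (see \cite{AH} for the classification of monotone tori in $\C P^2$), and the exact tori in Stein surfaces of Casals and Ng \cite{CN}.

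A torus is \emph{incompressible} if it is $\pi_1$-injective. An incompressible torus in an aspherical manifold bounds no nonconstant holomorphic disc, and an aspherical $4$-manifold has no Lagrangian sphere to twist along. The known results in this setting suggest uniqueness. Dimitroglou Rizell, Goodman and Ivrii \cite{DGI} proved that every exact Lagrangian torus in $T^*T^2$ is Hamiltonian isotopic to the zero section. Abouzaid and Smith \cite{AS} proved that Floer cohomology cannot tell a Maslov zero torus in the standard $T^4$ from a linear one. One might therefore expect that, in a product of surfaces or in $S^1\times N$, a Lagrangian isotopy of incompressible tori with zero flux can always be replaced by a Hamiltonian one. We show that this is false.

Let $(\Sigma,\sigma)$ be a closed surface of genus at least $2$ with an area form. Let $X$ be one of the following:
\begin{itemize}
\item $\Sigma\times\Sigma'$ with any product form, where $\Sigma'$ is closed of genus at least $1$;
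\item $S^1\times N$, where $N$ is the mapping torus of an area preserving diffeomorphism $\phi$ of $\Sigma$, with the form $\sigma+dt\wedge d\theta$. Here $t\in S^1$, and $\theta$ is the coordinate on the base circle of $N$.
\end{itemize}
A \emph{product torus} is the product of a simple closed curve in a fiber $\Sigma$ with a simple closed curve in $\Sigma'$, respectively with the factor $S^1$.

\begin{thr}\label{main}
The manifold $X$ contains incompressible Lagrangian tori $L_1,L_2,\dots$ with the following properties.
\begin{enumerate}
\item Each is Lagrangian isotopic to a product torus, and any two are joined by a Lagrangian isotopy with zero flux.
\item Any finitely many of them have lifts to a common finite cover of $X$ that are Hamiltonian isotopic to one another and to a product torus.
\item No two of them are Hamiltonian isotopic in $X$, and none is Hamiltonian isotopic to a product torus.
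\end{enumerate}
\end{thr}

The same mechanism works in the four-torus. There it distinguishes tori up to arbitrary symplectomorphisms.

\begin{thr}\label{four}
Give $T^4=T^2\times T^2$ a product form whose factors have different areas. Then $T^4$ contains infinitely many null-homotopic monotone Lagrangian tori, with the same monotonicity constant, such that no symplectomorphism of $T^4$ takes one to another. All of them are Lagrangian isotopic to a product of two contractible circles.
\end{thr}

Both theorems come from a local statement.

\begin{thr}\label{stein}
Let $\widehat F$ be the Liouville completion of a genus one surface with connected boundary. Then $\widehat F\times T^*S^1$ contains infinitely many exact Lagrangian tori that are Lagrangian isotopic, but pairwise not Hamiltonian isotopic.
\end{thr}

We briefly describe the proof. In $T^2\times T^*S^1$ we build tori $K_w$ whose meridian disc has the same area as $T^2$. A pseudoholomorphic torus homologous to $T^2$ has too little area to break along $K_w$. After stretching the neck, such curves therefore cannot cross $K_w$, and their total linking number with a longitude of $K_w$ is an invariant.

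The meridian disc is an ellipse that overlaps its own translates. It is embedded by tilting it into the cotangent direction. We let the direction of the tilt turn $w$ times along the longitude, and this forces the linking number to be $\pm w$. The equality of areas also makes $K_w$ exact once a point is removed from $T^2$. The Liouville flow then shrinks $K_w$ until it fits inside $X$.

Several ingredients have precedents. Tilting a disc to embed it over a smaller torus goes back to Polterovich (see \cite{Gu,LMS}). Our embedding is a Hamiltonian suspension, as in \cite{LM}. The signed count of tori is that of Taubes \cite{Ta}, and the area argument after neck stretching follows Cieliebak and Mohnke \cite{CM}. Kronheimer \cite{Kr} and Smirnov \cite{Sm} used curves excluded by their area to study families of symplectic forms. To our knowledge, the linking invariant and the three theorems are new.

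The results have limits. The tori $L_w$ are null-homologous, and we prove nothing about homologically essential tori. In Theorem \ref{main} we do not exclude that two of the tori are related by a non-Hamiltonian symplectomorphism. Our argument uses the fundamental group, and it does not decide whether such tori stay distinct in the simply connected manifolds $E(2)_K$.

\section{Preliminaries}\label{prel}

Let $\T=\C/(\Z+i\Z)$, with coordinate $x=x_1+ix_2$ and area form $dx_1\wedge dx_2$ of total area $1$. Let $\A=S^1\times\R=T^*S^1$, with coordinate $z=t+i\theta$ and form $dt\wedge d\theta$. The rescaling $(t,\theta)\mapsto(Rt,\theta/R)$ is symplectic, so we may give the circle any length $R$. We put
\[Y=\T\times\A,\]
and we also write $t$ for the class of the circle in a fundamental group.

In this section and the next, $M$ is either $Y$ or a four-torus with a constant symplectic form. All almost complex structures are tame. A \emph{$J$-torus} is a $J$-holomorphic map from a closed surface of genus one, up to reparametrization, subject to the following condition.
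\begin{itemize}
\item If $M=Y$, its projection to $\T$ has degree one. Its class is then that of the graph $\T_u$ of a homomorphism $u:\T\to S^1$, so it is primitive and has area $1$.
\item If $M$ is a four-torus, its class is primitive and has area $1$.
\end{itemize}

Let $\mathcal C$ be the set of constant tame structures on $Y$ for which no $\T_u$ is holomorphic. Constant structures preserving a given plane have codimension $2$. Near a given structure only finitely many $u$ can occur, because holomorphic curves of area $1$ have bounded Riemannian area. Hence $\mathcal C$ is open and connected.

For $I\in\mathcal C$ there is no $I$-holomorphic cycle in any class $[\T_u]$. Indeed, a nonzero constant $(2,0)$-form vanishes on holomorphic curves but has nonzero integral over $\T_u$.

We call $J$ on $Y$ \emph{admissible} if it equals an element of $\mathcal C$ outside a compact set. By the last remark and the monotonicity lemma, the $J$-tori of a compact family of admissible structures stay in a compact set. On a four-torus, every tame structure is called admissible.

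Since $M$ is aspherical and $\pi_1(M)$ is free abelian, $J$-tori are $\pi_1$-injective, and they can neither bubble nor become nodal. They are simple because their classes are primitive, and they have index $0$. We use the following standard consequences \cite{MS,Ta}.
\begin{itemize}
\item The $J$-tori of a compact admissible family form a compact space.
\item For generic $J$ there are finitely many, each with a sign. The sign is $+1$ when the normal Cauchy--Riemann operator is complex linear and invertible.
\item A generic path of structures gives a compact oriented cobordism between the signed sets at its ends.
\end{itemize}
On $Y$ we write $Z(J)$ for the $2$-cycle given by the signed sum of all $J$-tori. On a four-torus, $Z(J,A)$ is the signed sum of those in the class $A$.

We need one family of structures for which $Z(J)$ can be computed. For a small function $U:\A\to\C$, let $J_U$ be the structure on $Y$ whose $(1,0)$-forms are spanned by
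\[dx,\qquad dz-U(z)\,d\bar x .\]

\begin{lm}\label{JU}
If $R$ is large and $U$ is $C^1$-small, the $J_U$-tori are exactly the fibers $\T\times\{z_0\}$ with $U(z_0)=0$. Such a fiber is regular if the zero is nondegenerate. It has sign $+1$ if in addition $U$ is holomorphic near $z_0$.
\end{lm}

\begin{proof}
The projection of a $J_U$-torus to $\T$ is holomorphic of degree one, so the torus is the graph of a map $f:\T\to\A$ with $f_{\bar x}=U(f)$. By monotonicity its diameter is bounded independently of $R$. Thus $f$ lifts to $\C$ when $R$ is large.

Let $f_0$ be the mean of $f$. Fourier series and the fact that $f_{\bar x}$ has mean zero give, in $L^2$ norms,
\[\pi\|f-f_0\|\le\|f_{\bar x}\|\le\|U(f)-U(f_0)\|\le\sup|dU|\cdot\|f-f_0\|.\]
Hence $f$ is constant, with value a zero $z_0$ of $U$.

The normal operator is $\xi\mapsto\xi_{\bar x}-dU_{z_0}\xi$. The same estimate shows that its kernel consists of constants in $\ker dU_{z_0}$. It has index $0$, and it is complex linear when $dU_{z_0}$ is.
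\end{proof}

\section{Construction of the invariant}\label{inv}

We consider Lagrangian tori $L\subset M$ with the following property:
\begin{itemize}
\item[$(*)$] every class in $\pi_2(M,L)$ has integral area, and the image of $\pi_1(L)$ in $\pi_1(M)$ is $\langle t\rangle$ if $M=Y$ and trivial if $M$ is a four-torus.
\end{itemize}
A \emph{neck} for $L$ is a Weinstein neighborhood $V$, identified with a cotangent disc bundle of a flat metric on $L$. A structure $J$ is \emph{adapted} if it has the standard form for neck stretching on $V$, as in \cite[Section 2]{CM}. Stretching gives tame structures $J^\tau$, for $\tau\ge0$, that agree with $J$ outside $V$.

\begin{lm}\label{avoid}
Suppose that $L$ satisfies $(*)$. For any compact family of adapted admissible structures $J$, and all sufficiently large $\tau$, no $J^\tau$-torus meets $L$.
\end{lm}

\begin{proof}
Otherwise, SFT compactness \cite{BEHWZ,CM} produces a limit building of genus one with a component in $T^*L$. Its components in $M\setminus L$ have positive areas, and these areas add up to $1$. Since $T^*L$ is exact, at least one circle of the domain is pinched to a Reeb orbit.

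Every pinched circle is either null-homotopic in $M$ or homotopic into $L$. By $(*)$, the image of $\pi_1(L)$ meets the fundamental group of a $J$-torus trivially. So every pinched circle is contractible in the domain. This has two consequences.

First, one component has genus one and carries the whole fundamental group of the domain. It must lie in $M\setminus L$, so it has positive area.

Second, an innermost circle pinched to a Reeb orbit bounds a plane. Closed geodesics of a flat torus are not contractible, so this plane also lies in $M\setminus L$. Its area is positive and integral, hence at least $1$.

The total area therefore exceeds $1$, a contradiction.
\end{proof}

Choose an adapted admissible $J$, and take $\tau$ beyond the threshold of Lemma \ref{avoid}. Let $J'$ be a small generic perturbation of $J^\tau$. By compactness, no $J'$-torus meets $L$.

If $M=Y$ and $c\subset L$ is a loop in the class $t\in\pi_1(Y)$, choose a half-cylinder $\Gamma_c$ running from $c$ to the end $\theta=-\infty$. Define
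\[\ell(L,c)=Z(J')\cdot\Gamma_c\in\Z .\]
The choice of $\Gamma_c$ is irrelevant, because the intersection form of $Y$ vanishes.

If $M$ is a four-torus and $A$ is a primitive class of area $1$, define a homomorphism
\[\ell_A:\pi_2(M,L)\to\Z,\qquad \ell_A(d)=Z(J',A)\cdot d .\]
By compactness, $\ell_A=0$ for all but finitely many $A$.

\begin{pr}\label{well}
These quantities do not depend on $J$, $\tau$ or $J'$, and they do not change when the neck is shrunk. They are preserved, provided the neck is carried along, by
\begin{itemize}
\item compactly supported symplectomorphisms and $\theta$-translations of $Y$;
\item all symplectomorphisms of the four-torus.
\end{itemize}
\end{pr}

\begin{proof}
Since $\mathcal C$ is connected, any two adapted admissible structures are joined by a compact path of such structures. Apply Lemma \ref{avoid} to this path. We obtain a cobordism between the two cycles that is disjoint from $L$, so the intersection numbers agree.

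If the neck is shrunk, choose $J$ cylindrical on the shell between the two necks. The two stretched families then differ by radial diffeomorphisms of $V$ that fix $L$, so they give the same numbers.

Finally, the maps in the statement carry all the choices for $L$ to valid choices for its image.
\end{proof}

We do not need independence of the neck, because our computation will hold for every neck.

\section{Construction of the tori}\label{tori}

Consider the ellipse
\[E=\{y\in\C:\ y_1^2+4y_2^2<0.81\},\]
whose area is larger than $1$. Fix rescaled copies $D\Subset D'\Subset D''\Subset E$, where $D$ has area $1$. Let $\Omega\subset D'$ be a closed annular neighborhood of $\partial D$, so thin that $D'\setminus\Omega$ has area larger than $1$. Put
\[r=\operatorname{dist}(D',\partial D''),\qquad \delta=3+1/r,\qquad\kappa=11\delta .\]
These constants are fixed once and for all.

Given an integer $w\ge1$, take $R\ge2\pi w$ and put $\nu=-2\pi w/R$. Define
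\begin{gather*}
e:E\times(\R/R\Z)\times(-2\delta,2\delta)\longrightarrow Y,\\
e(y,t,s)=\big(e^{i\nu t}(y+\kappa/\nu),\ t,\ s+h(y)\big),\qquad h(y)=\kappa y_1+\tfrac12\nu|y|^2 .
\end{gather*}

\begin{lm}\label{emb}
The map $e$ is a symplectic embedding for the form $dy_1\wedge dy_2+dt\wedge ds$.
\end{lm}

\begin{proof}
We have
\begin{equation}\label{de}
dx=e^{i\nu t}\big(dy+i(\kappa+\nu y)\,dt\big),\qquad d\theta=ds+dh .
\end{equation}
Hence $dx_1\wedge dx_2=dy_1\wedge dy_2+dh\wedge dt$ and $dt\wedge d\theta=dt\wedge ds+dt\wedge dh$. So $e$ is symplectic.

Suppose that $e(y,t,s)=e(y',t,s')$ with $y\ne y'$. Then $e^{i\nu t}(y-y')$ is a nonzero lattice vector, so $|y-y'|\ge1$. Since $|y_2-y_2'|<0.9$, we get $|y_1-y_1'|>0.4$. Therefore
\[|s-s'|=|h(y)-h(y')|>0.4\kappa-\tfrac12>4\delta,\]
which is impossible.
\end{proof}

We define a Lagrangian torus and a solid torus bounded by it:
\[K_w=e(\partial D\times S^1\times\{0\}),\qquad S=e(\overline D\times S^1\times\{0\}).\]
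Let $c_0=e(\{0\}\times S^1\times\{0\})$ be the core of $S$. The group $\pi_2(Y,K_w)$ is generated by the meridian disc of $S$, which has area $1$. The core represents the class $t$. Hence $K_w$ satisfies $(*)$.

Now put
\[B=e(\overline{D''}\times S^1\times[-\delta,\delta]),\qquad V_1=e(\Omega\times S^1\times[-1,1]).\]
By the \emph{product structure} on $B$ we mean the one for which $y$ and $t+is$ are holomorphic.

\begin{lm}\label{barrier}
If $J$ equals the product structure on $B\setminus V_1$, then no $J$-torus meets $S$.
\end{lm}

\begin{proof}
Let $C$ be a $J$-torus. We use the coordinates $(y,t,s)$ on $B$.

Suppose that every $s\in[2,\delta-1]$ is attained at a point of $C$ with $y\in\overline{D'}$. Then $B\setminus V_1$ contains at least $1/(2r^2)$ disjoint balls of radius $r$ centered on $C$. By monotonicity, $C$ has area at least $\pi r^2$ in each. This is impossible, since $C$ has area $1$. So some $s_+\in[2,\delta-1]$ is not attained, and likewise some $s_-\in[1-\delta,-2]$ is not attained.

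Let $C_0$ be the part of $C$ in $D'\times S^1\times(s_-,s_+)$. The projection $y:C_0\to D'$ is proper, so it has a degree. It is holomorphic over $D'\setminus\Omega$, so the degree is nonnegative. A positive degree would give $C$ an area of at least $\operatorname{area}(D'\setminus\Omega)>1$. Hence the degree is zero, and $y$ is locally constant over $D'\setminus\Omega$.

A component of $C_0$ over a point of $D'\setminus\Omega$ would map properly and holomorphically onto the annulus $S^1\times(s_-,s_+)$. Then $C$ would attain $s_\pm$, which was excluded. Thus $y(C_0)\subset\Omega$, so $C_0$ is compact and is either empty or all of $C$. The symplectic form is exact on $B$, so $C_0$ is empty.
\end{proof}

\section{Infinitely many Lagrangian tori}\label{many}

\begin{pr}\label{value}
Fix $w$ and take $R$ sufficiently large. For every neck of $K_w$, and every loop $c\subset K_w$ in the class $t$, we have $|\ell(K_w,c)|=w$. The value of $\ell(K_w,c)$ does not depend on $c$.
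\end{pr}

\begin{proof}
We deform a structure as in Lemma \ref{barrier} to a structure $J_U$, without letting any curve cross $c_0$.

\smallskip\noindent\emph{Step 1: the linear model.}
Let $\mathcal C_0$ be the set of constant tame structures on $\R^4$ for which the $x$-plane is not complex. It is connected, for the same reason as $\mathcal C$. It is preserved by the rotations $\rho_\psi(x,z)=(e^{i\psi}x,z)$.

Let $I_0$ be the push-forward of the standard structure by the linear symplectic map
\[(y,t,s)\mapsto(y+i\kappa t,\ t,\ s+\kappa y_1).\]
The preimage of the $x$-plane is $\{t=0,\ s=-\kappa y_1\}$, which is not complex. So $I_0\in\mathcal C_0$.

Choose a path $I_\mu$ in $\mathcal C_0$, for $0\le\mu\le1$, from $I_0$ to the structure $J_U$ with $U$ equal to a small constant $\eta>0$. Let $\widetilde I_\mu$ be the structure on $Y$ that equals $(\rho_{\nu t})_*I_\mu$ at $(x,t,\theta)$. Then $\widetilde I_1=J_U$ with $U=\eta e^{i\nu t}$.

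By monotonicity there is a constant $d$, independent of $R$, such that connected curves of area $1$ have diameter less than $d$ for all structures close to the $\widetilde I_\mu$. Fix $\Theta>d+2\delta+\kappa+1$. The slab $\{|\theta|\le\Theta\}$ then contains the image of $e$.

By \eqref{de}, the push-forward under $e$ of the product structure differs from $\widetilde I_0$ by $O(1/R)$ in every $C^k$ norm. Using a cut-off function of $(y,s)$ that does not depend on $R$, we obtain an admissible structure $J_0$ with two properties. It equals the product structure on $B$, and it is within $O(1/R)$ of $\widetilde I_0$ on the slab.

\smallskip\noindent\emph{Step 2: the end of the deformation.}
Put $\zeta=e^{-2\pi iz}$ on the cylinder of circumference $1$. Choose a small function $U_0$ on this cylinder such that:
\begin{itemize}
\item $U_0=\eta e^{-2\pi iwt}$ for $|\theta|\le1$, and $U_0=\eta$ for $|\theta|$ large;
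\item all zeros of $U_0$ are nondegenerate;
\item there are exactly $w$ zeros with $\theta<0$, and $U_0$ is holomorphic near them.
\end{itemize}
On $\theta<-1$ we obtain $U_0$ by interpolating with a multiple of $\zeta^w-a$, for a small $a>0$.

Set $U(z)=U_0(z/R)$ and $J_1=J_U$. For large $R$, the structure $J_1$ is admissible, it equals $\widetilde I_1$ on the slab, and Lemma \ref{JU} applies to it.

Let $\Gamma_{c_0}$ be the half-cylinder obtained by translating $c_0$ downward in $\theta$. It meets each of the $w$ fibers in $\{\theta<0\}$ once, transversally and with the same sign. These fibers count positively, so
\begin{equation}\label{count}
|Z(J_1)\cdot\Gamma_{c_0}|=w .
\end{equation}

\smallskip\noindent\emph{Step 3: no curve crosses the core.}
Join $J_0$ to $J_1$ by a path $J_\mu$ of admissible structures that is within $O(1/R)$ of $\widetilde I_\mu$ on the slab. We claim that, for large $R$, no $J_\mu$-torus meets $c_0$.

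Suppose that such tori exist for a sequence $R\to\infty$. They have diameter less than $d$, so they lie in the slab and lift to $\T\times\R^2$. Translate the lifts so that they pass through the origin. Since $\nu\to0$, a subsequence of the translated structures converges, on the relevant compact set, to a constant structure in $\mathcal C_0$.

Gromov compactness now gives a holomorphic cycle in the class $[\T]$ for this constant structure. Integrating its $(2,0)$-form shows that the $x$-plane is complex, a contradiction.

\smallskip\noindent\emph{Step 4: conclusion.}
Given a neck of $K_w$, shrink it into the interior of $V_1$. Modify $J_0$ inside $V_1$ so that it becomes adapted, and then stretch. By Lemma \ref{barrier}, no torus meets $S$ at any stage of this process.

The loops $c$ and $c_0$ are homotopic in $S$, and avoiding $S$ or $c_0$ is an open condition on compact families. Together with Step 3, this gives $\ell(K_w,c)=Z(J_1)\cdot\Gamma_{c_0}$. The proposition follows from \eqref{count}.
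\end{proof}

From now on we rescale the circle to have length $1$. We next make the tori exact and small.

Choose a primitive $\lambda$ of the area form on $\T\setminus\{0\}$ that equals $(\varrho^2/2-1/2\pi)\,d\varphi$ in polar coordinates near $0$. Its Liouville field points toward the puncture. So the complement of a small disc about $0$ is a Liouville domain. We denote its completion by $\widehat F$ and put
\[W=\widehat F\times\A,\qquad\Lambda=\lambda-\theta\,dt .\]
The set $W^\circ=(\T\setminus\{0\})\times\A$ is open in both $W$ and $Y$, and the backward Liouville flow preserves it.

Let $F\subset\T\setminus\{0\}$ be the image of the Liouville domain under the backward flow for some positive time. Its area can be made as small as we like. Put $\A_\epsilon=\{|\theta|<\epsilon\}$. The backward flow carries any compact subset of $W$ into $F\times\A_\epsilon$.

\begin{pr}\label{small}
For every such $F$ and every $\epsilon>0$, there are Lagrangian tori $L_w\subset F\times\A_\epsilon$, for $w\ge1$, such that:
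\begin{enumerate}
\item[(a)] $L_w$ is exact for $\Lambda$;
\item[(b)] $L_w$ is Lagrangian isotopic in $F\times\A_\epsilon$ to $\gamma\times S^1\times\{0\}$, where $\gamma$ is parallel to $\partial F$;
\item[(c)] as a torus in $Y$, $L_w$ satisfies $(*)$, and for every neck $\ell(L_w,c)$ is independent of $c$ and equal to $\pm w$.
\end{enumerate}
\end{pr}

\begin{proof}
Write $P(t)\in\C$ for the loop traced by the $x$-coordinate of $c_0$. The ellipse $E$ lies in the open unit disc, so $e^{i\nu t}y$ is a lattice vector only when $y=0$. Hence the image of $e$ meets the cylinder $\{x=P(t)\}$ exactly where $y=0$.

For $0\le a\le1$, choose smoothly a function $H_a(x,t)$ whose Hamiltonian vector field in the variable $x$ equals $P(t)$ near $x=aP(t)$. We regard $H_a$ as a Hamiltonian on $Y$ that is independent of $\theta$. Its flow is complete, preserves $t$, and commutes with $\theta$-translations. The time one map $\Phi$ sends $x$ to $x+P(t)$ near $\{x=0\}$.

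It follows that $K'_w=\Phi^{-1}(K_w)$ lies in $W^\circ$. After cutting off $H_a$, we see that it is the image of $K_w$ under a compactly supported Hamiltonian isotopy.

The meridian disc of $K'_w$ has area $1$, and it crosses $\{x=0\}$ once, positively. The integral of $\lambda$ over a small circle about $0$ tends to $-1$. By Stokes' theorem, the integral of $\Lambda$ over the meridian is $1-1=0$. A translation in $\theta$ makes the other period vanish as well. So we may assume that $K_w'$ is exact.

Replacing $D$ by smaller rescaled copies gives a Lagrangian isotopy of $K_w'$ in $W^\circ$. Near $y=0$, the map $\Phi^{-1}e$ is symplectic, preserves $t$, and has $x$-component $e^{i\nu t}y$. In the coordinates of Section \ref{tori} it therefore has the form
\[(y,t,s)\mapsto\big(e^{i\nu t}y,\ t,\ s+\tfrac12\nu|y|^2+k(t)\big)\]
for some function $k$. Deform the small ellipse to a round circle, and then deform $k$ to a constant. This ends at the product of a circle about the puncture with a circle $\{\theta=\mathrm{const}\}$.

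Let $L_w$ be the image of $K_w'$ under the backward Liouville flow, for a time long enough to bring this whole isotopy into $F\times\A_\epsilon$. This proves (a) and (b).

The flow moves $K_w'$ through exact Lagrangians in $W^\circ$. Such an isotopy is induced by a compactly supported Hamiltonian isotopy of $Y$. Hence (c) follows from Propositions \ref{well} and \ref{value}.
\end{proof}

\begin{co}\label{exact}
For $w\neq w'$, the tori $L_w$ and $L_{w'}$ are not isotopic through exact Lagrangians in $W$.
\end{co}

\begin{proof}
Such an isotopy has compact image, so the backward Liouville flow carries it into $W^\circ$. Concatenating with the flows of its two ends gives an exact isotopy from $L_w$ to $L_{w'}$ in $W^\circ$. This is induced by a compactly supported Hamiltonian isotopy of $Y$. Proposition \ref{well} and part (c) above then give $w=w'$.
\end{proof}

Together with Proposition \ref{small}(a) and (b), this proves Theorem \ref{stein}.

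\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
There is a symplectic covering $\Sigma\times\A\to X$ that is injective on $\Sigma\times\A_\epsilon$ for small $\epsilon$. For $S^1\times N$ it is the infinite cyclic cover. For $\Sigma\times\Sigma'$ it comes from the annular cover of $\Sigma'$ associated with a nonseparating simple closed curve.

Choose $F$ of small area, and embed it in $\Sigma$, preserving area, as a genus one subsurface. The cover of $\Sigma$ corresponding to $\pi_1(F)$ is the union of $F$ with an annulus of infinite area. It is therefore symplectomorphic to $\widehat F$ relative to $F$. We obtain symplectic coverings
\[W\longrightarrow\Sigma\times\A\longrightarrow X\]
that embed $F\times\A_\epsilon$ in $X$. We regard the tori of Proposition \ref{small} as tori in $X$.

\smallskip\noindent\emph{Part (1).}
By (b), each $L_w$ is Lagrangian isotopic to a product torus. It is incompressible, with fundamental group $\langle\gamma,t\rangle$. The resulting isotopy from $L_w$ to $L_{w'}$ stays in $F\times\A_\epsilon$ and has exact ends, so its flux is zero.

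\smallskip\noindent\emph{Part (2).}
The cover of $X$ corresponding to $\langle\gamma,t\rangle$ is the product of $\A$ with an annulus whose two ends have infinite area. We identify it with $T^*T^2$, factor by factor, so that the pull-back of $\Lambda$ differs from the canonical form by an exact form. Each $L_w$ then lifts to an exact Lagrangian torus in $T^*T^2$.

By \cite{DGI}, every such torus is Hamiltonian isotopic to the zero section. Finitely many of these isotopies are contained in one compact set.

The subgroup $\langle\gamma,t\rangle$ is separable in $\pi_1(X)$. For $\Sigma\times\Sigma'$ this follows from Scott's theorem \cite{Sc}. For $S^1\times N$ it follows by applying that theorem to the fiber and passing to characteristic subgroups of finite index. Hence the compact set embeds in an intermediate finite cover of $X$ \cite{Sc}. There the zero section becomes a product torus.

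\smallskip\noindent\emph{Part (3).}
Suppose that $L_w$ and $L_{w'}$ are Hamiltonian isotopic in $X$. The isotopy lifts to an exact isotopy in $W$, from $L_w$ to some lift $\widehat L$ of $L_{w'}$. By Corollary \ref{exact}, it suffices to show that $\widehat L=L_{w'}$.

Consider first the image of $\widehat L$ in $\Sigma\times\A$. If $X=\Sigma\times\Sigma'$ and $\Sigma'$ has genus at least $2$, the curve in $\Sigma'$ has only one closed lift to $\A$. So the image is $L_{w'}$.

In the other cases, the image is the translate of $L_{w'}$ by a deck transformation. This transformation preserves $\sigma$ on the first factor and shifts $\theta$ by some amount $p$. For a loop in $\Sigma\times\A$ in the class $t$, define its action as
\[\int_\Delta\sigma-\oint\theta\,dt,\]
where $\Delta$ is a disc in $\Sigma$ bounded by the projection of the loop. For a loop in $W$ in the class $t$, the action of its image equals $\oint\Lambda$. So the action vanishes on both $L_{w'}$ and the image of $\widehat L$. The deck transformation changes the action by $-p$. Hence $p=0$, and the image is again $L_{w'}$.

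The subgroup $\pi_1(F)$ is malnormal in $\pi_1(\Sigma)$. So a loop in $F$ homotopic to $\partial F$ has only one closed lift to $\widehat F$. It follows that $\widehat L=L_{w'}$, as required.

Finally, suppose that $L_w$ is Hamiltonian isotopic to a product torus. The lifted isotopy ends at an exact torus in $W$ that is a product. Its first factor is a simple closed curve in $\widehat F$ homotopic to $\partial F$. This curve bounds a compact subsurface, whose area is positive and equals the integral of $\lambda$ over the curve. This contradicts exactness.
\end{proof}

For Theorem \ref{four}, rescale the form so that $T^4=\T\times Q$, where the torus $Q$ has area larger than $1$. Choose a disc $\Delta\subset Q$ of area $1$. Identify a collar of $\partial\Delta$ with the closure of $\A_\epsilon$, so that $\Delta$ lies on the side $\theta<0$. Then $\T\times\overline{\A_\epsilon}$ is a subset of both $Y$ and $T^4$.

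Write $J_\eta$ for the structure $J_U$ with $U$ equal to the constant $\eta$. For small $\eta>0$ it belongs to $\mathcal C$. The next lemma lets us compare the counts in $Y$ and in $T^4$.

\begin{lm}\label{collar}
For all small $\eta>0$ the following holds. Let $J$ be a structure on $Y$ or on $T^4$ that equals $J_\eta$ on $G=\T\times\{\epsilon/2\le|\theta|\le\epsilon\}$. Then no $J$-torus meets $\T\times\{|\theta|=3\epsilon/4\}$, where on $T^4$ we consider only tori in the class $[\T]$.
\end{lm}

\begin{proof}
Suppose that such tori $C_k$ exist for a sequence $\eta_k\to0$. Since $J_{\eta_k}\in\mathcal C$, no $C_k$ is contained in $G$. After passing to a subsequence, $\theta$ takes on $C_k\cap G$ all the values in a fixed interval.

The areas are bounded. So a further subsequence converges in the interior of $G$, as currents and in the Hausdorff sense, to a cycle that is holomorphic for the standard product structure.

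The projection of $C_k$ to the second factor has degree zero. A component of the limit that is not a fiber $\T\times\{z\}$ would give the limit positive degree. So the limit is a finite union of fibers, and $\theta$ takes only finitely many values on it. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Take the tori $L_w\subset F\times\A_{\epsilon/2}$ of Proposition \ref{small}, and regard them as tori in $T^4$. By (b), they are Lagrangian isotopic to a product of two contractible circles. In particular they are null-homotopic.

The group $\pi_2(T^4,L_w)$ has a basis $d_1,d_2$ of the following form. The disc $d_1$ is the meridian disc, which we may take inside $\T\times\A_{\epsilon/2}$. The disc $d_2$ is bounded by a loop $c$ in the class $\pm t\in\pi_1(F\times\A_\epsilon)$. It consists of a cylinder from $c$ to $\{\theta=-\epsilon\}$, followed by a copy of $\Delta\setminus\A_\epsilon$.

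The disc $d_1$ has area $1$, and $d_2$ has area $1+\oint_c\Lambda=1$. Both have Maslov index $2$, by the isotopy to a product. So each $L_w$ is monotone, with a constant independent of $w$, and satisfies $(*)$.

Fix $\eta$ as in Lemma \ref{collar}. Fix also a structure on $\T\times(Q\setminus\A_{\epsilon/2})$ that equals $J_\eta$ on $G$, and for which the tori in the class $[\T]$ contained in this region are regular. These choices do not depend on $w$.

Given $w$ and a small neck of $L_w$, extend this structure over $\T\times\A_{\epsilon/2}$ by an adapted one. Use the same structure on $\T\times\A_\epsilon\subset Y$, and extend it to $Y$ by $J_\eta$. Then stretch both and perturb them inside $\T\times\A_{\epsilon/2}$.

By Lemma \ref{collar}, the tori in the class $[\T]$ in $T^4$ fall into two groups. Those in $\T\times\A_{3\epsilon/4}$ are exactly the $J$-tori of $Y$, with the same signs. (Every class $[\T_u]$ maps to $[\T]$, because $t$ is null-homotopic in $T^4$.) The others do not depend on $w$. They miss $d_1$, and their total intersection number $m$ with $d_2$ does not depend on $w$.

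By Proposition \ref{small}(c), the number $\ell(L_w,c)$ does not change when a meridian is added to $c$. So $Z(J)\cdot d_1=0$ in $Y$. We conclude that, for every neck,
\begin{equation}\label{last}
\ell_{[\T]}(d_1)=0,\qquad \ell_{[\T]}(d_2)=\pm w+m .
\end{equation}

Now fix $w$ and a neck of $L_w$. Only finitely many $\ell_A$ are nonzero, so their images form a finite set $\mathcal S$ of subgroups of $\Z$. Suppose that a symplectomorphism takes $L_w$ to $L_{w'}$. Carry the neck along and apply Proposition \ref{well} and \eqref{last} to $L_{w'}$. We find that $(\pm w'+m)\Z\in\mathcal S$ for one choice of sign.

This leaves finitely many possibilities for $w'$. Hence each $L_w$ is equivalent to only finitely many of the others, and an infinite subfamily is pairwise inequivalent.
\end{proof}

\end{document}
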